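\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\FPT}{\textsf{FPT}}
\newcommand{\LSID}{\textsc{LSID}}
\newcommand{\LSIDlong}{\textsc{List Strong Immersion Deletion}}
\newcommand{\FOdp}{\textsf{FO+dp}}

\title{Strong Immersion Testing Is Fixed-Parameter Tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A graph $H$ is strongly immersed in a graph $G$ if the vertices of $H$ can be mapped to distinct vertices of $G$, and the edges of $H$ to edge-disjoint paths that join the images of their ends and avoid all other images. Grohe, Kawarabayashi, Marx and Wollan (STOC 2011) conjectured that testing this relation is fixed-parameter tractable, parameterized by the size of $H$. We prove their conjecture, even when every vertex of $H$ has a list of permitted images. More generally, deciding whether $k$ vertex or edge deletions can destroy all such immersions of a finite family of graphs is fixed-parameter tractable, parameterized by $k$ and the size of the family. No restriction is placed on $G$. The algorithm combines recursive understanding with mimicking networks, following the scheme that Golovach and Thilikos used for clustering.
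\end{abstract}

\section{Introduction}\label{sec:intro}

Minors, topological minors and immersions are three classical ways in which one graph can be contained in another. An \emph{immersion} of $H$ in $G$ maps the vertices of $H$ to distinct \emph{branch vertices} of $G$, and the edges of $H$ to pairwise edge-disjoint paths between the corresponding branch vertices. It is \emph{strong} if no path runs through a further branch vertex. Without this requirement one speaks of a \emph{weak} immersion. Strong immersion thus lies between the topological minor relation and weak immersion. Both notions were the subject of well-quasi-ordering conjectures of Nash-Williams, and Robertson and Seymour proved the one for weak immersions~\cite{RS23}. The structure of graphs that exclude a strong immersion was studied in~\cite{MW,DK} and described by Dvo\v{r}\'ak and Wollan~\cite{DW}.

\medskip
\noindent{\bf Parameterized algorithms for containment problems.}
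Each of these relations is \textsf{NP}-hard to test when $H$ is part of the input. One therefore asks whether the test is fixed-parameter tractable (\FPT), that is, whether it takes time $f(H)\cdot n^{\Oh(1)}$ on $n$-vertex graphs. Robertson and Seymour~\cite{RS13} proved this for minors, and an almost-linear algorithm is now known~\cite{KPS}. For the other relations, trying all choices of branch vertices and running the disjoint paths algorithm of~\cite{RS13} gives a polynomial whose degree grows with $|V(H)|$.

Grohe, Kawarabayashi, Marx and Wollan~\cite{GKMW} removed this dependence for topological minors and, by a reduction, for weak immersions. They pointed out that their reduction does not work for strong immersions, and conjectured that this case is \FPT{} as well~\cite[Section~6]{GKMW}. To our knowledge, the conjecture has remained open.

Later work went in several directions. Fomin et al.~\cite{FLPSZ} showed that hitting topological minors by $k$ vertex deletions is \FPT. Giannopoulou et al.~\cite{GPRTW} studied the hitting of weak immersions by edge deletions. There are meta-theorems for logics with a predicate for \emph{vertex}-disjoint paths, on graphs that exclude a minor~\cite{GST} or a topological minor~\cite{SSSTV,SSSSTV}. Recently, Barabash et al.~\cite{BGMMW} gave an \FPT{} algorithm for a different notion, full immersions in labeled tour graphs.

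\medskip
\noindent{\bf Our results.}
We prove the conjecture by solving the following more general problem.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\LSIDlong{} (\LSID)

\smallskip
\begin{tabular}{@{}lp{0.85\textwidth}@{}}
\emph{Input:} & A graph $G$, pairwise disjoint graphs $H_1,\ldots,H_p$ (the \emph{patterns}), a list $L(u)\subseteq V(G)$ for each pattern vertex $u$, a set $D\subseteq V(G)\cup E(G)$, and an integer $k\geq 0$.\\
\emph{Task:} & Decide whether there is $F\subseteq D$ with $|F|\leq k$ such that no $H_i$ has a strong immersion in $G-F$ that maps each of its vertices $u$ into $L(u)$.
\end{tabular}
\end{minipage}}
\end{center}

Let $h$ be the total number of vertices and edges of the patterns. Our main result, Theorem~\ref{thm:general}, is that \LSID{} can be solved in time $f(h,k)\cdot(|V(G)|+|E(G)|)^{\Oh(1)}$, where $f(h,0)$ is computable. The conjecture is the case of one pattern, full lists and $k=0$. With full lists and arbitrary $k$, we get the analogue for strong immersions of the theorem of Fomin et al. Lists can prescribe roots, and they also express problems such as \textsc{Multiway Cut} (the pattern is an edge) and \textsc{Subset Feedback Vertex Set} (the pattern is a loop). In contrast, the list version of topological minor testing is \textsf{W[1]}-hard already for $k=0$; see Section~\ref{sec:concl}.

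We use \emph{recursive understanding}~\cite{KT,GKMW,CCHPP} in the form that Golovach and Thilikos~\cite{GT} developed for \textsc{Clustering to Given Connectivities}. Their scheme applies mimicking networks on both sides of a small separator. First, the unknown exterior of a piece is represented by a finite family of small networks. The piece is solved against each of them, and the solutions are marked. Then the piece itself is replaced by a network that is exact on the marked part. We do the same with networks that mimic edge-disjoint routings instead of cuts. The benefit is that the patterns never change during the recursion. This matters because our separators must be larger than the patterns, while cutting a pattern along a separator would make it grow with the separator.

Unlike~\cite{GT}, we have to work with vertex separators, because a single branch vertex may block arbitrarily many edges. The main work specific to our problem concerns graphs with no small balanced separator. If such a graph has many vertices of large degree, one of them serves as a hub through which long paths can be routed. Hubs are familiar from the structure theory of immersions~\cite{Wollan,DK}. We show that an immersion is then certified by a subgraph of bounded size, which can be found by random separation~\cite{CCC}. These certificates play the role of the restricted BFS subgraphs of~\cite{GT}. If there are few vertices of large degree, we reduce to topological minors by adapting the twin and marker gadgets of~\cite{GKMW}.

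\paragraph{Paper organization.} Section~\ref{sec:defs} fixes notation and states the results that we cite. Section~\ref{sec:simple} contains the algorithm for simple graphs and vertex deletions. Section~\ref{sec:general} extends it to all instances and derives the consequences. Section~\ref{sec:concl} closes with a hardness remark and some questions.

\section{Preliminaries}\label{sec:defs}

Graphs are finite and undirected. They may have loops and parallel edges unless they are called simple. We write $n=|V(G)|$. A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. The graph $G$ is \emph{$(q,s)$-unbreakable} if every separation of order at most $s$ has $|A|\leq q$ or $|B|\leq q$.

\begin{observation}\label{obs:unbr}
Let $G$ be $(q,s+k)$-unbreakable, let $G'$ be a supergraph of $G$ with at most $a$ new vertices, and let $F\subseteq V(G')$ with $|F|\leq k$. Then $G'-F$ is $(q+a,s)$-unbreakable.
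\end{observation}

To see this, add $F$ to both sides of a separation of $G'-F$ and restrict it to $G$.

\paragraph{Models.}
A \emph{model} of a pattern $H$ in $G$ consists of an injective \emph{branch map} $\varphi\colon V(H)\to V(G)$, with $\varphi(u)\in L(u)$ for all $u$, and pairwise edge-disjoint subgraphs $P_e$ for $e\in E(H)$. If $e=uu'$ with $u\neq u'$, then $P_e$ is a path from $\varphi(u)$ to $\varphi(u')$. If $e$ is a loop at $u$, then $P_e$ is a cycle through $\varphi(u)$. In both cases, $P_e$ avoids $\varphi(w)$ whenever $w$ is not an end of $e$. It suffices to exhibit trails with these properties, closed and nonempty for loops, since they contain the required paths and cycles.

A graph with lists is \emph{clean} if no pattern has a model in it. A \emph{solution} is a set $F\subseteq D$ with $|F|\leq k$ such that $G-F$ is clean.

\paragraph{Known results.}
The letter $f$ stands for functions that may differ between statements. All exponents hidden in $n^{\Oh(1)}$ are absolute constants. The graphs in the next four propositions are simple.

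\begin{proposition}[\cite{GKMW}]\label{prop:top}
One can test whether $H$ is a topological minor of $G$ in time $f(H)\cdot n^3$, with $f$ computable.
\end{proposition}

For $T\subseteq V(G)$, call a set of disjoint pairs of vertices of $T$ \emph{linkable} if the pairs can be joined by vertex-disjoint paths with no internal vertex in $T$. The next statement comprises the disjoint paths algorithm and the irrelevant vertex theorem. For the computability of the bounds, see~\cite{KW,GKMW}.

\begin{proposition}[\cite{RS13,RS22}]\label{prop:dp}
There are computable functions $f$ and $w$ with the following properties. Linkability can be tested in time $f(|T|)\cdot n^3$. If $G$ has treewidth greater than $w(|T|)$, then there is a vertex $v\notin T$ such that $G$ and $G-v$ have the same linkable sets of pairs.
\end{proposition}

\begin{proposition}[\cite{Courcelle,Seese}]\label{prop:mso}
Given an integer $w$ and a monadic second-order sentence with constants and with quantifiers over vertex and edge sets, one can decide whether the sentence holds in some graph of treewidth at most $w$.
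\end{proposition}

The logic \FOdp{} extends first-order logic by predicates stating that given pairs of vertices can be joined by vertex-disjoint paths. It expresses that a fixed graph is a topological minor~\cite{SSV}. It also expresses this after the deletion of given vertices, which can be added as trivial paths.

\begin{proposition}[\cite{SSSTV}]\label{prop:fodp}
Given an \FOdp{} sentence $\psi$ and a graph $G$ that excludes $K_t$ as a topological minor, one can decide whether $G$ satisfies $\psi$ in time $f(|\psi|,t)\cdot n^3$.
\end{proposition}

We do not assume that the function in Proposition~\ref{prop:fodp} is computable. That proposition is used only when $k\geq 1$, and all bounds that do not depend on it are computable. The last tool is obtained by composing a perfect hash family with all colorings of its range.

\begin{proposition}[\cite{NSS}]\label{prop:color}
Given an $n$-element set and integers $a,b$, one can construct in time $f(a,b)\cdot n^{\Oh(1)}$ a family of $b$-colorings of the set such that every $b$-coloring of at most $a$ elements extends to a member of the family.
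\end{proposition}

\section{\LSIDlong{} for simple graphs}\label{sec:simple}

An instance is \emph{simple} if $G$ and all patterns are simple graphs and $D\subseteq V(G)$.

\begin{theorem}\label{thm:simple}
Simple instances of \LSID{} can be solved in time $f(h,k)\cdot n^{\Oh(1)}$, where $f(h,0)$ is computable.
\end{theorem}

Throughout this section the patterns are simple, only vertices are deletable, and $h\geq1$ is an upper bound on the total size of the patterns. Subsection~\ref{sec:aux} constructs the mimicking networks, Subsection~\ref{sec:high} treats unbreakable graphs, and Subsection~\ref{sec:proof} gives the recursion.

\subsection{Auxiliary results}\label{sec:aux}

\paragraph{Finding separations.}
The following lemma is essentially known~\cite{CCHPP,LRSZ}. We prove the version that we need.

\begin{lemma}\label{lem:break}
Given $G$ and positive integers $q$ and $s$, one can in time $f(q,s)\cdot n^{\Oh(1)}$ either find a separation $(A,B)$ of order at most $s$ with $|A\setminus B|>q$ and $|B\setminus A|>q$, or correctly conclude that $G$ is $(q',s)$-unbreakable for $q'=s+2^{s+1}q(q+1)$.
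\end{lemma}

\begin{proof}
Take the red--blue colorings of $V(G)$ given by Proposition~\ref{prop:color} for $a=s+2q(q+1)$. For each coloring, consider the components of the subgraph induced by the blue vertices and perform two tests.
\begin{itemize}
\item[(i)] Are there two components, each with more than $q$ vertices, that are separated by at most $s$ vertices outside them? For each pair, this is a maximum flow computation.
\item[(ii)] Are there $2q+2$ components with the same neighborhood, of size at most $s$?
\end{itemize}
A positive answer yields the required separation. In case (ii), we put $q+1$ of the components on each side.

Suppose that some separation $(A,B)$ of order at most $s$ has $|A|,|B|>q'$. If both $A\setminus B$ and $B\setminus A$ contain a connected set of $q+1$ vertices, then (i) succeeds when these two sets are blue and $A\cap B$ is red. Otherwise, one of the two sides induces more than $2^s(2q+2)$ components, each with at most $q$ vertices. Some $2q+2$ of them have the same neighborhood, and (ii) succeeds when they are blue and $A\cap B$ is red.
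\end{proof}

\paragraph{Mimicking routings.}
Let $R$ be a graph and let $T\subseteq V(R)$ be a set of \emph{terminals}. A \emph{demand graph} on $T$ is a loopless graph $J$ with vertex set $T$ and at most $h$ edges between any two vertices. We say that $R$ \emph{realizes} $J$ if $R$ has edge-disjoint paths, one joining the ends of each edge of $J$, with no internal vertex in $T$. The \emph{profile} of $(R,T)$ is the set of demand graphs that $R$ realizes.

Suppose that $G$ is the union of edge-disjoint subgraphs $R$ and $Q$ with $V(R)\cap V(Q)\subseteq T$. Consider a model in $G$ whose branch vertices in $R$ all belong to $T$. Cut its paths at the vertices of $T$. Each resulting segment lies in $R$ or in $Q$, and the segments in $R$ have both ends in $T$. These pairs of ends form the \emph{trace} of the model on $(R,T)$. A path has at most one segment between two given terminals, so the trace is a demand graph, and $R$ realizes it.

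\begin{observation}\label{obs:reroute}
In this situation, let $R'$ be a graph that contains $T$, is otherwise disjoint from $Q$, and realizes the trace. Substituting the realizing paths for the segments in $R$ gives a model in $R'\cup Q$ with the same branch map. It avoids every vertex of $T\cup V(Q)$ that the original model avoids.
\end{observation}

Indeed, the substitution produces edge-disjoint trails, and the internal vertices of the new segments are neither terminals nor branch vertices. The computability argument in the next lemma is adapted from~\cite[Lemma~2.2]{GKMW}.

\begin{lemma}\label{lem:mimic}
There is a computable function $\mu$ such that every pair $(R,T)$ has the same profile as some pair $(R',T)$ in which $R'$ is simple, $T$ is independent, and $|V(R')|\leq\mu(h,|T|)$. Such a graph $R'$ can be found in time $f(h,|T|)\cdot(|V(R)|+|E(R)|)^{\Oh(1)}$.
\end{lemma}

\begin{proof}
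Let $r=|T|$ and discard the loops of $R$. Define a simple graph $R^*$ as follows. It has a vertex for every edge of $R$, and two such vertices are adjacent if the edges share an end outside $T$. It also has $hr$ copies of each terminal $x$, and each copy is adjacent to all edges incident with $x$. Let $T^*$ be the set of all copies.

Given a demand graph $J$, assign distinct copies of the terminals to the ends of its edges. Then $R$ realizes $J$ if and only if the resulting pairs are linkable in $R^*$ with respect to $T^*$. By Proposition~\ref{prop:dp}, we can therefore compute the profile. We then enumerate the simple graphs that contain $T$ as an independent set, in order of size, until one has the same profile.

It remains to bound the size of this graph. Delete edges and isolated nonterminals from $R$ as long as the profile is unchanged. By Proposition~\ref{prop:dp}, $R^*$ now has treewidth at most $w=w(hr^2)$. In a tree decomposition of $R^*$, drop the copies and replace each edge of $R$ by its nonterminal ends. The edges at a nonterminal form a clique of $R^*$, so this gives a tree decomposition of $R-T$. Hence $R$ has treewidth at most $2w+1+r$. Subdividing every edge makes $R$ simple and $T$ independent. It preserves the profile and leaves the treewidth at most $2w+2+r$.

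There are finitely many sets of demand graphs on $T$. For each, the statement that $T$ is independent and that this set is the profile is a monadic second-order sentence. By Proposition~\ref{prop:mso}, we can decide which sets occur in treewidth at most $2w+2+r$, and find a smallest witness for each by enumeration. Let $\mu(h,r)$ be the largest size of these witnesses.
\end{proof}

\paragraph{Contexts.}
An \emph{annotated graph} is a graph with a list for every pattern vertex and a set of deletable vertices. Let $G$ be an annotated graph with a \emph{boundary} $X\subseteq V(G)$. A \emph{context} for $(G,X)$ is an annotated graph $Q$ with $V(Q)\cap V(G)=X$. We write $G\oplus Q$ for the annotated graph obtained by taking the disjoint union of the edge sets, and the unions of the vertex sets, of the lists and of the deletable sets. Vertices outside $X$ are renamed when necessary. If $G$ and $Q$ are simple and $X$ is independent in one of them, then $G\oplus Q$ is simple.

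A \emph{skeleton} is a context obtained as follows. Take a demand graph on a set $T\supseteq X$ with $|T\setminus X|\leq h$ and subdivide each edge once. Choose any lists contained in $T$, and let no vertex be deletable. Up to renaming, the number and the size of the skeletons are bounded by computable functions of $h$ and $|X|$.

\begin{lemma}\label{lem:compress}
There is a computable function $\gamma$ with the following property. Let $G$ be an annotated graph with deletable set $D$, and let $X\subseteq Z\subseteq V(G)$. Then there is a simple annotated graph $G'$ with at most $\gamma(h,|Z|)$ vertices, in which $Z$ is an independent set and $D\cap Z$ is the deletable set, such that
\[
(G\oplus Q)-F\text{ is clean}\quad\Longleftrightarrow\quad(G'\oplus Q)-F\text{ is clean}
\]
for every context $Q$ for $(G,X)$ and every $F\subseteq Z\cup V(Q)$ with $|F|\leq k$.

Suppose moreover that $G$ is simple and that, for every pattern, every skeleton $S$ and every $F_0\subseteq Z$ with $|F_0|\leq k$, we are given the branch map of a model in $(G\oplus S)-F_0$ whenever one exists. Then $G'$ can be computed in time $f(h,|Z|)\cdot n^{\Oh(1)}$.
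\end{lemma}

\begin{proof}
Choose one branch map for each pattern, $S$ and $F_0$ for which a model exists. Let $Z'$ consist of $Z$ and all vertices of $G$ in the images of these maps. Then $|Z'|$ is bounded by a computable function of $h$ and $|Z|$. Let $G_1$ be $G$ with all lists intersected with $Z'$. Let $G'$ be the graph given by Lemma~\ref{lem:mimic} for $(G,Z')$, with the lists of $G_1$ and the deletable set $D\cap Z$. The bounds on size and time follow.

Fix $Q$ and $F$. Every model in $(G_1\oplus Q)-F$ is a model in $(G\oplus Q)-F$. Conversely, suppose that a pattern has a model in $(G\oplus Q)-F$. Let $T$ consist of $X$ and the branch vertices in $Q$, and let $J$ be the trace on $(Q,T)$. Let $S$ be the skeleton built from $J$, with the lists of $Q$ intersected with $T$. Put $F_0=F\cap Z=F\cap V(G)$. By Observation~\ref{obs:reroute}, the pattern has a model in $(G\oplus S)-F_0$. By the choice of $Z'$, it has one in $(G_1\oplus S)-F_0$. The trace of this second model on $(S,T)$ is a subgraph of $J$. So it is realized in $Q$ by segments of the first model, and these avoid $F$. Applying Observation~\ref{obs:reroute} again, we obtain a model in $(G_1\oplus Q)-F$.

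Finally, consider a model in $G_1\oplus Q$ or in $G'\oplus Q$. Its branch vertices in $G_1$, respectively $G'$, belong to $Z'$, and $F\subseteq Z'\cup V(Q)$. As $(G_1,Z')$ and $(G',Z')$ have the same profile, Observation~\ref{obs:reroute} transfers models that avoid $F$ in both directions.
\end{proof}

\subsection{High connectivity phase}\label{sec:high}

In this subsection $G$ is simple and $(q,2h+k)$-unbreakable, with $q\geq 1$. A vertex is \emph{heavy} if its degree in $G$ is at least $q+2h$, and \emph{light} otherwise. These words always refer to $G$, even when some vertices have been deleted.

A \emph{sketch} of a pattern $H$ consists of an injective map $\varphi\colon V(H)\to V(G)$, with $\varphi(u)\in L(u)$ for all $u$, together with one of the following for each edge $e=uu'$ of $H$.
\begin{itemize}
\item A \emph{bridge}. This is a path from $\varphi(u)$ to $\varphi(u')$ of length at most $2q$, all of whose vertices are light.
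\item Two \emph{legs}, one at $u$ and one at $u'$. A leg at $u$ is a path of length at most $q$ that starts at $\varphi(u)$. All its vertices except possibly the last are light, and it has length exactly $q$ or ends at a heavy vertex.
\end{itemize}
All bridges and legs must be pairwise edge-disjoint, and those of $e$ must avoid $\varphi(w)$ for every $w\notin\{u,u'\}$. If $\varphi(u)$ is heavy, the legs at $u$ have length zero. A sketch has at most $c=h(2q+3)$ vertices.

\begin{lemma}\label{lem:sketch}
Suppose that $G$ has more than $h+k$ heavy vertices, and let $F\subseteq V(G)$ with $|F|\leq k$. A pattern $H$ has a model in $G-F$ if and only if it has a sketch that avoids $F$.
\end{lemma}

\begin{proof}
Given a model, keep $P_e$ as a bridge if its length is at most $2q$ and all its vertices are light. Otherwise, follow $P_e$ from each end until a heavy vertex or length $q$ is reached. The two legs so obtained are edge-disjoint, because $P_e$ contains a heavy vertex or is longer than $2q$. This gives a sketch.

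Conversely, take a sketch that avoids $F$, and let $\Phi=\varphi(V(H))$. Choose a heavy vertex $z\notin\Phi\cup F$. We build a flow network on $V(G)\setminus F$ with sink $z$ and a new source $\sigma$. For each $u\in V(H)$ there is an arc from $\sigma$ to $\varphi(u)$ of capacity $\deg_H(u)$. Each edge $xy$ of $G-F$ gives an arc of capacity one from $x$ to $y$ if $y\notin\Phi$, and one from $y$ to $x$ if $x\notin\Phi$. Thus flow enters $\Phi$ only from $\sigma$.

Let $\{\sigma\}\cup Y$ be the source side of a minimum cut, and put $N=V(G)\setminus(Y\cup\Phi\cup F)$. Then $z\in N$. The cut consists of the source arcs to $\Phi\setminus Y$ and the arcs from $Y$ to $N$. Its capacity is at most $2|E(H)|$. Decompose an acyclic integral maximum flow into paths. Every arc of the cut is saturated, and no path returns to the source side. The parts of these paths from the cut onwards give the following pairwise edge-disjoint paths to $z$, which we call \emph{exits}.
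\begin{itemize}
\item For every edge between $Y$ and $N$, there is an exit that starts with this edge and then stays in $N$.
\item For every $u$ with $\varphi(u)\notin Y$, there are $\deg_H(u)$ exits that start at $\varphi(u)$ and then stay in $N$.
\end{itemize}

\medskip\noindent{\bf Claim A.} \emph{The set $Y$ has at most $q$ vertices, and all of them are light.}

\smallskip\noindent\emph{Proof of Claim A.}
Let $S$ consist of $\Phi\cup F$ and the vertices of $Y$ that have a neighbor in $N$. Then $|S|\leq |V(H)|+k+2|E(H)|\leq 2h+k$. The pair $(A,B)=(Y\cup S,N\cup S)$ is a separation of $G$ with $A\cap B=S$. All neighbors of the heavy vertex $z$ lie in $B$, so $|B|>q$. By unbreakability, $|A|\leq q$. A vertex of $Y$ has at most $q-1$ neighbors in $A$ and at most $2h$ in $N$, so it is light. \hfill$\diamond$

\medskip
We now route each edge $e=uu'$ of $H$. If its bridge or one of its legs has a subpath from $\varphi(u)$ to $\varphi(u')$ that avoids $N$, we use that subpath. Otherwise, we connect both ends to $z$. We describe this for $u$.

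If $\varphi(u)\notin Y$, we use a fresh exit that starts at $\varphi(u)$. If $\varphi(u)\in Y$, we follow the bridge of $e$, or its leg at $u$, starting from $\varphi(u)$. This path does not stay in $Y$. For a leg this follows from Claim A, and for a bridge it holds because the first case does not apply. The path cannot reach $\varphi(u')$ before it meets $N$, and it contains no third vertex of $\Phi$. Hence it first leaves $Y$ along an edge to $N$. We continue along the exit that starts with this edge. Joining the two connections at $z$ gives a walk from $\varphi(u)$ to $\varphi(u')$ that avoids $F$ and the rest of $\Phi$.

The parts taken from the sketch are pairwise edge-disjoint. This includes the two ends of one bridge, since each stops at its first vertex in $N$. Each edge of these parts either has no end in $N$ or joins $Y$ to $N$. In particular, each exit is used at most once. All other edges that we use belong to exits, and lie inside $N$ or join $\Phi\setminus Y$ to $N$. So the walks are edge-disjoint trails, and they yield a model.
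\end{proof}

A sketch is small, but it may contain vertices of unbounded degree, so we cannot simply enumerate the sketches. We use the fact that different parts of a sketch are never \emph{required} to meet at a heavy vertex.

\begin{lemma}\label{lem:find}
Given $F\subseteq V(G)$ and a pattern $H$, one can find a sketch of $H$ that avoids $F$, or report that there is none, in time $f(q,h)\cdot n^{\Oh(1)}$.
\end{lemma}

\begin{proof}
We try every partition $(U_1,\ldots,U_b)$ of $V(H)$ and every coloring of $V(G)$ with colors $0,\ldots,b$ from the family of Proposition~\ref{prop:color} for $a=c$.

A \emph{fragment} for $U_j$ specifies $\varphi$ on $U_j$. For each edge with an end in $U_j$, it specifies a leg at each of its ends in $U_j$; if both ends are in $U_j$, it may specify a bridge instead. These objects must satisfy the conditions of a sketch among themselves, avoid $F$, and obey two rules.
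\begin{itemize}
\item[(a)] Either $U_j$ is a single vertex and is mapped to a heavy vertex of color $j$, or there is a connected set of at most $c$ light vertices of color $j$ that contains $\varphi(U_j)$ and all light vertices of the fragment.
\item[(b)] If a leg at $u$ for the edge $uu'$ has positive length and ends at a heavy vertex, then this vertex has color $0$ or a color $i$ with $U_i=\{u'\}$.
\end{itemize}
There are at most $n(q+2h)^{2c}$ connected sets of at most $c$ light vertices, and each has at most $c(q+2h)$ neighbors. So we can search for a fragment for each $U_j$ separately by brute force.

If every class has a fragment, their union is a sketch. Indeed, the map $\varphi$ is injective by (a). Different fragments share no light vertex. Each edge of a fragment has a light end, so they share no edge either. It remains to consider a heavy branch vertex $\varphi(w)$ on a leg at $u$ for the edge $uu'$. If the leg has length zero, then $w=u$. Otherwise, $\varphi(w)$ has the color of the class $\{w\}$ by (a), and (b) gives $w=u'$.

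Conversely, suppose that some sketch avoids $F$, and let $K$ be the set of its light vertices. Every component of $G[K]$ contains a branch vertex. Form one class from the preimage of each component, and a singleton class for each $u$ with $\varphi(u)$ heavy. Give each component and each heavy branch vertex the index of its class as its color. Give the other heavy vertices of the sketch color $0$. One of the colorings that we try extends this coloring, and for it the sketch splits into fragments that satisfy (a) and (b).
\end{proof}

\begin{lemma}\label{lem:unbreakable}
Simple instances of \LSID{} in which $G$ is $(q,2h+k)$-unbreakable can be solved in time $f(q,h,k)\cdot n^{\Oh(1)}$, where $f(q,h,0)$ is computable.
\end{lemma}

\begin{proof}
Suppose first that $G$ has more than $h+k$ heavy vertices. We branch, starting from $F=\emptyset$. By Lemma~\ref{lem:find}, we look for a sketch of some pattern that avoids $F$. If there is none, then $F$ is a solution by Lemma~\ref{lem:sketch}. If there is one, then by the same lemma every solution that contains $F$ also contains a vertex of this sketch. We abandon the branch if $|F|=k$. Otherwise, we try adding to $F$ each of the at most $c$ deletable vertices of the sketch. The search tree has at most $c^k$ leaves.

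From now on, $G$ has at most $h+k$ heavy vertices. Identify the pattern vertices with distinct elements of $\{1,\ldots,h\}$, and put $L(0)=D$ and $d=h+1$. We construct a graph $G^\circ$ with three kinds of vertices.
\begin{itemize}
\item Each $v\in V(G)$ has $d$ pairwise nonadjacent \emph{twins} $v^1,\ldots,v^d$.
\item Each edge $vv'$ of $G$ has an \emph{edge vertex}, adjacent to all twins of $v$ and of $v'$.
\item For each $u$ that is $0$ or a pattern vertex, and each $v\in L(u)$, there is a \emph{center} $c_{u,v}$, adjacent to all twins of $v$.
\end{itemize}
Let $t=d(h+k+2)+q+3h$. Only twins of heavy vertices can have degree at least $t$ in $G^\circ$, and there are fewer than $t$ of them.

For $0\leq u\leq h$, let the \emph{marker} $M_u$ be the complete bipartite graph $K_{t+u,\,t+2h-u}$. Obtain $\widehat G$ from $G^\circ$ by attaching a new copy of $M_u$ at each center $c_{u,v}$, that is, by identifying one vertex of the copy with the center. For a pattern $H$, obtain $\widehat H$ by attaching at each $u\in V(H)$ a copy of $M_u$ and $d-\deg_H(u)\geq 1$ pendant leaves. For $F\subseteq V(G)$, let $\widehat F$ be the set of twins of the vertices of $F$.

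\medskip\noindent{\bf Claim B.} \emph{Every subdivision of $M_u$ in $\widehat G$ is one of the attached copies of $M_u$.}

\smallskip\noindent\emph{Proof of Claim B.}
The subdivision is $2$-connected, so it lies in $G^\circ$ or in one attached marker. It has at least $2t$ vertices of degree at least $t$, which excludes $G^\circ$. All markers have the same number of vertices. So $M_u$ is a spanning subgraph of some $M_w$. A connected bipartite graph has a unique bipartition, and hence $u=w$. \hfill$\diamond$

\medskip\noindent{\bf Claim C.} \emph{A pattern $H$ has a model in $G-F$ if and only if $\widehat H$ is a topological minor of $\widehat G-\widehat F$.}

\smallskip\noindent\emph{Proof of Claim C.}
Given a model, map $u$ and its marker to $c_{u,\varphi(u)}$ and its marker. Number the edges of $H$. Route the $j$-th edge $e$ through the edge vertices of $P_e$ and the $j$-th twins of the vertices of $P_e$. The immersion is strong, so exactly $\deg_H(u)$ twins of $\varphi(u)$ are used. Map the leaves at $u$ to the remaining twins.

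Conversely, take a subdivision of $\widehat H$ in $\widehat G-\widehat F$. By Claim B, the marker at $u$ occupies a whole copy of $M_u$, attached at some center $c_{u,v}$. Since $u$ has neighbors outside its marker, it is mapped to this center. Put $\varphi(u)=v\in L(u)$. The $d$ edges at $u$ outside the marker correspond to $d$ paths leaving $c_{u,v}$. So these paths use all twins of $v$. In particular, $v\notin F$, and no other path meets a twin of $v$. The map $\varphi$ is injective, since otherwise a twin on the path to a leaf of $u$ would also lie on a path at another pattern vertex.

The path for an edge $uu'$ of $H$ lies in $G^\circ$. Two successive twins on it belong to the same vertex of $G$, or are joined through an edge vertex. The path therefore projects to a trail in $G-F$ from $\varphi(u)$ to $\varphi(u')$ that avoids the other branch vertices. Each edge vertex is used at most once, so these trails are edge-disjoint. \hfill$\diamond$

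\medskip
If $k=0$, we apply Claim C and Proposition~\ref{prop:top} to every pattern. Let $k\geq 1$. By Claim B, the centers $c_{0,v}$ are exactly the vertices that lie in a subgraph isomorphic to $M_0$ and have a neighbor outside it. These outside neighbors are the twins of $v$. So the sets $\widehat{\{v\}}$ for $v\in D$ are first-order definable from one parameter. By Claim C, the existence of a solution is expressed by the following \FOdp{} sentence, whose length is bounded in terms of $q$, $h$ and $k$: there are at most $k$ such sets whose deletion leaves no $\widehat H_i$ as a topological minor. Fewer than $t$ vertices of $\widehat G$ have degree greater than $2t+2h+d$. Hence $\widehat G$ excludes $K_{2t+2h+d+2}$ as a topological minor, and Proposition~\ref{prop:fodp} applies.
\end{proof}

The algorithm of Lemma~\ref{lem:unbreakable} also produces witnesses, with polynomial overhead, because unbreakability does not depend on the lists or on $D$. To find a minimum solution, determine the least sufficient budget. Then remove vertices from $D$ as long as a solution within this budget remains. To find a branch map for one pattern, set $k=0$ and remove vertices from the lists as long as a model remains. At the end, every list is a singleton.

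\subsection{Proof of Theorem~\ref{thm:simple}}\label{sec:proof}

Put $s=2h+2k$. Two annotated graphs $G$ and $G'$ that contain $X$ are \emph{$X$-equivalent} if, for every context $Q$, the instance $G\oplus Q$ has a solution exactly when $G'\oplus Q$ has one. In the next lemma it is essential that the bound $q$ does not depend on $q'$.

\begin{lemma}\label{lem:border}
There is a computable integer $q=q(h,k)\geq 1$ with the following property. Given a simple $(q',s)$-unbreakable annotated graph $G$ and $X\subseteq V(G)$ with $|X|\leq 2s$, one can compute an $X$-equivalent simple annotated graph with at most $q$ vertices in time $f(q',h,k)\cdot n^{\Oh(1)}$.
\end{lemma}

\begin{proof}
Let $D$ be the deletable set of $G$. Let $\mathcal C$ be the family, up to renaming, of all simple contexts with at most $\gamma(h,|X|)$ vertices in which $X$ is independent. For each $C\in\mathcal C$ and each $W\subseteq X$ with $|W|\leq k$, we find a smallest set $F_{C,W}\subseteq D\setminus X$ such that
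\[
|F_{C,W}|+|W|\leq k\qquad\text{and}\qquad (G\oplus C)-(W\cup F_{C,W})\text{ is clean},
\]
if such a set exists. By Observation~\ref{obs:unbr}, the simple graph $(G\oplus C)-W$ is $(q'+\gamma(h,|X|),2h+k)$-unbreakable. So Lemma~\ref{lem:unbreakable} performs this search. Let $Z$ be the union of $X$ and all sets $F_{C,W}$. Its size is bounded by a computable function of $h$ and $k$.

\medskip\noindent{\bf Claim D.} \emph{For every context $Q$, if $G\oplus Q$ has a solution, then it has one contained in $Z\cup V(Q)$.}

\smallskip\noindent\emph{Proof of Claim D.}
Split a solution into $W\subseteq X$, $F_G\subseteq V(G)\setminus X$ and $F_Q\subseteq V(Q)\setminus X$. Apply Lemma~\ref{lem:compress} to the graph $Q-F_Q$, with $X$ in the roles of both $X$ and $Z$, and with $G$ as the context. It gives $C\in\mathcal C$ such that, for every $F'\subseteq V(G)$ with $|F'|\leq k$,
\[
(G\oplus Q)-(F_Q\cup F')\text{ is clean}\quad\Longleftrightarrow\quad(G\oplus C)-F'\text{ is clean}.
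\]
Taking $F'=W\cup F_G$ shows that $F_{C,W}$ exists and that $|F_{C,W}|\leq|F_G|$. Taking $F'=W\cup F_{C,W}$ shows that $F_Q\cup W\cup F_{C,W}$ is a solution. \hfill$\diamond$

\medskip
Now apply Lemma~\ref{lem:compress} to $G$, $X$ and $Z$. It requires branch maps in the graphs $(G\oplus S)-F_0$, where $S$ is a skeleton and $|F_0|\leq k$. These graphs are simple and unbreakable by Observation~\ref{obs:unbr}, so Lemma~\ref{lem:unbreakable} supplies the maps. Let $G'$ be the result. The solutions of $G'\oplus Q$ are exactly the solutions of $G\oplus Q$ that are contained in $Z\cup V(Q)$. By Claim D, $G'$ is $X$-equivalent to $G$. It has at most $\gamma(h,|Z|)$ vertices, which is bounded by a computable function of $h$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take $q$ from Lemma~\ref{lem:border}. We describe a recursive procedure. It receives a simple annotated graph $G$ and a boundary $X$ with $|X|\leq 2s$, and returns an $X$-equivalent simple annotated graph with at most $q$ vertices.

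Run Lemma~\ref{lem:break} with $q$ and $s$. If it reports that $G$ is $(q',s)$-unbreakable, finish by Lemma~\ref{lem:border}. Otherwise we have a separation $(A,B)$ of order at most $s$ with $|A\setminus B|>q$ and $|B\setminus A|>q$. By symmetry, assume that $|X\cap(A\setminus B)|\leq s$. Then $X_A=(X\cap A)\cup(A\cap B)$ has at most $2s$ vertices.

Let $G_A=G[A]$, with the inherited annotation. Let $R$ be the context for $(G_A,X_A)$ that has vertex set $B\cup X_A$, contains the edges of $G$ not in $G_A$, and carries the annotation of $V(G)\setminus A$. Then $G=G_A\oplus R$, and $X_A$ is independent in $R$. A recursive call on $(G_A,X_A)$ returns a graph $G_A'$. Put $G^*=G_A'\oplus R$. This graph is simple and contains $X$.

For every context $Q$ for $(G,X)$, the union of $R$ and $Q$ is a context for $(G_A,X_A)$. Hence $G^*$ is $X$-equivalent to $G$. We return the result of a second recursive call, on $(G^*,X)$.

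Let $a=|A|$, so that $q<a<n$. The two calls receive graphs with $a$ and at most $n-a+q<n$ vertices. By induction, the total number of calls is at most $\max\{1,2(n-q)-1\}$, because
\[
1+\bigl(2(a-q)-1\bigr)+\bigl(2(n-a)-1\bigr)=2(n-q)-1.
\]
Outside its recursive calls, each call takes time $f(h,k)\cdot n^{\Oh(1)}$.

We run the procedure with $X=\emptyset$ and solve the resulting instance by brute force. Equivalence for the empty context shows that the answer is correct. If $k=0$, then Proposition~\ref{prop:fodp} is never used, and all bounds are computable.
\end{proof}

\section{The algorithm for \LSIDlong}\label{sec:general}

We now allow loops, parallel edges and edge deletions.

\begin{theorem}\label{thm:general}
\LSID{} can be solved in time $f(h,k)\cdot(|V(G)|+|E(G)|)^{\Oh(1)}$, where $f(h,0)$ is computable.
\end{theorem}

\begin{proof}
Subdivide every edge of $G$ and of each pattern twice. The resulting graphs are simple, and the patterns have total size at most $5h$. The old pattern vertices keep their lists. The list of each new pattern vertex is the set of all new vertices of $G$. Replace each edge in $D$ by one of its two subdividing vertices. This gives a simple instance, and a bijection $F\mapsto F'$ between the subsets of the old and the new deletable sets.

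Suppose that a pattern $H$ has a model in $G-F$. For each $e\in E(H)$, map the two new vertices of $e$, in order, to the two new vertices of the first edge of $P_e$. No other path uses these vertices. So we obtain a model of the subdivided pattern that avoids $F'$.

Conversely, take a model of the subdivided pattern that avoids $F'$. For each $e\in E(H)$, concatenate the three paths that represent $e$. The result is a nonempty trail between old vertices. The new vertices have degree two, so the trail traverses whole subdivided edges. It thus corresponds to a trail in $G-F$, which avoids the images of the vertices of $H$ that are not ends of $e$. These trails are edge-disjoint and give a model of $H$. The two instances are equivalent, and Theorem~\ref{thm:simple} applies.
\end{proof}

For $k=0$, an instance has no solution exactly when some pattern has a model. This proves the conjecture of Grohe, Kawarabayashi, Marx and Wollan.

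\begin{corollary}\label{cor:test}
Given graphs $H$ and $G$, one can decide whether $H$ is strongly immersed in $G$ in time $f(H)\cdot(|V(G)|+|E(G)|)^{\Oh(1)}$, with $f$ computable. The same holds if each vertex of $H$ must be mapped into a given list.
\end{corollary}

Taking full lists, and $D=V(G)$ or $D=E(G)$, gives the hitting problems.

\begin{corollary}\label{cor:hit}
Given a finite family $\mathcal H$ of graphs, deciding whether $k$ vertex deletions, or $k$ edge deletions, can destroy all strong immersions of members of $\mathcal H$ is \FPT{} parameterized by $k$ and the total size of $\mathcal H$.
\end{corollary}

Theorem~\ref{thm:general} also holds for weak immersions with lists. Cutting the paths of a weak immersion of $H$ at the branch vertices gives a strong immersion of a graph $J$ on $V(H)$. This graph has at most $|V(H)||E(H)|$ edges, and $H$ is weakly immersed in $J$ with the identity as branch map. Conversely, a strong immersion of any such $J$ yields a weak immersion of $H$ with the same branch map. So it suffices to replace each pattern $H$ by all these graphs $J$, with the lists of $H$.

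\section{Conclusion}\label{sec:concl}

We showed that strong immersions can be tested and hit in \FPT{} time on all graphs, even with lists. The proof relies on the fact that a heavy vertex outside the branch set can carry any number of paths. For topological minors this fails, and lists then make the problem hard. We include the short argument, with no claim of novelty.

\begin{observation}
Topological minor testing with lists for the branch vertices is \textsf{W[1]}-hard, parameterized by the size of the pattern.
\end{observation}

\begin{proof}
Take an instance of \textsc{Multicolored Clique} with independent color classes $V_1,\ldots,V_\ell$. Replace each edge $uv$ by two new adjacent vertices $x_{uv}$ and $y_{uv}$, both adjacent to $u$ and $v$. Obtain the pattern by applying the same operation to the complete graph on $\{1,\ldots,\ell\}$. The list of $i$ is $V_i$. The lists of $x_{ij}$ and $y_{ij}$ consist of the vertices $x_{uv}$ and $y_{uv}$, respectively, with $u\in V_i$ and $v\in V_j$. A multicolored clique gives a copy of the pattern that respects the lists.

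Conversely, suppose that a subdivision of the pattern respects the lists and maps $x_{ij}$ to $x_{uv}$. The three paths at $x_{uv}$ leave through $u$, $v$ and $y_{uv}$. The third cannot continue to $u$ or $v$, so $y_{uv}$ is the image of $y_{ij}$. Then each of $u$ and $v$ lies on two different paths and is therefore a branch vertex. By the lists, $u$ and $v$ are the images of $i$ and $j$. So the images of $1,\ldots,\ell$ form a clique.
\end{proof}

We made no attempt to optimize the running time. Its dependence on the parameter is very large, and it is natural to ask for explicit bounds and for an almost-linear dependence on the size of $G$. Another question is whether \LSID{} remains \FPT{} when the deletable elements have arbitrary weights and we seek a lightest solution of size at most $k$. The case that our argument leaves open is that of unbreakable graphs with few heavy vertices, where Proposition~\ref{prop:fodp} gives no control over weights.

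\end{document}
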